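\documentclass{amsart}
\usepackage{amssymb}

\title{Saturation of Tensor Products with Two Regular Weights in Simply Laced Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\V{\mathbb{V}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\p{\mathfrak{p}}
\def\O{\mathcal{O}}
\def\K{\mathcal{K}}
\def\S{\mathcal{S}}
\def\M{\mathcal{M}}
\def\LL{\mathfrak{L}}
\def\Gr{\mathrm{Gr}}
\def\Ad{\operatorname{Ad}}
\def\Wt{\operatorname{Wt}}
\def\gr{\operatorname{gr}}

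\begin{document}

\begin{abstract}
Let $\g$ be a simple Lie algebra of type $A$, $D$, or $E$. We determine which irreducible representations occur in a tensor product $V_\lambda\otimes V_\mu$ with $\lambda$ and $\mu$ regular. The main results are: (1) the Kapovich--Millson saturation conjecture holds whenever two of the three weights are regular, the third being arbitrary; (2) the highest weights of $V_\lambda\otimes V_\mu$ are exactly the dominant weights obtained from those of $V_{\lambda-\rho}\otimes V_{\mu-\rho}$ by adding distinct positive roots; (3) if $\lambda$ is regular and $\kappa$ is a sum of distinct fundamental weights, then every dominant weight of the form $\lambda+(\text{a weight of }V_\kappa)$ is a highest weight of $V_\lambda\otimes V_\kappa$. The proofs use no case analysis, so they cover $E_6$, $E_7$, and $E_8$. They rest on a degeneration of $G/B\times G/B$ to a subvariety of the affine Grassmannian whose torus fixed points record the components of the tensor product.
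\end{abstract}

\maketitle

\section{Introduction}

One purpose of type-independent models for crystals, such as Littelmann paths \cite{Li} and the alcove path model \cite{LP,Le}, is to carry the combinatorics of Young tableaux over to all root systems. These models give a Littlewood--Richardson rule for the multiplicity $c_{\lambda\mu}^\nu$ of $V_\nu$ in $V_\lambda\otimes V_\mu$. They do not tell us when the set being counted is nonempty. In type $A$, that question is answered by the {\em saturation theorem} of Knutson and Tao \cite{KT}: if $\lambda+\mu-\nu$ lies in the root lattice $Q$, then
\begin{equation}\label{sat}
c_{n\lambda,n\mu}^{n\nu}\ne0\ \text{ for some }n\ge1\quad\Longrightarrow\quad c_{\lambda\mu}^\nu\ne0\,.
\end{equation}
In every type, the hypothesis of (\ref{sat}) is equivalent to an explicit finite system of linear inequalities \cite{BK}. Kapovich and Millson \cite[Conjecture 1.4(1)]{KM1} conjectured that (\ref{sat}) holds in all simply laced types.

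We prove the following statements for $\g$ simply laced.
\begin{enumerate}
\item The implication (\ref{sat}) holds whenever two of the weights $\lambda,\mu,\nu$ are regular (Theorem \ref{main}). Thus, for regular $\lambda$ and $\mu$, the inequalities of \cite{BK} and the congruence modulo $Q$ describe all the components of $V_\lambda\otimes V_\mu$, including those on the walls of the dominant chamber.
\item For regular $\lambda$ and $\mu$, we have $c_{\lambda\mu}^\nu\ne0$ if and only if $\nu$ is obtained by adding distinct positive roots to the highest weight of a component of $V_{\lambda-\rho}\otimes V_{\mu-\rho}$ (Theorem \ref{shift}).
\item If $\lambda$ is regular and $\kappa$ is a sum of distinct fundamental weights, then $c_{\lambda\kappa}^\nu\ne0$ if and only if $\nu-\lambda$ is a weight of $V_\kappa$ (Theorem \ref{full}).
\end{enumerate}
We do not prove the whole conjecture. In type $E$, our results leave open the triples in which at least two weights are singular, apart from those covered by (3).

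After the background in Section \ref{prelim}, we prove (3) in Section \ref{triangles}. The argument moves one vertex of a triangle in the affine Grassmannian, so as to lengthen a singular side while keeping an adjacent regular side fixed.

In Section \ref{degen}, we degenerate $G/B\times G/B$, polarized by $(\lambda,\mu)$, to a projective variety $Z(\lambda,\mu)$ in the affine Grassmannian. The hypothesis of (\ref{sat}) places $\nu$ in the moment polytope of $Z(\lambda,\mu)$. On the other hand, $c_{\lambda\mu}^\nu\ne0$ if and only if $Z(\lambda,\mu)$ contains the torus fixed point indexed by $\nu$ (Theorem \ref{fixed}). This criterion comes from the positivity of a Segre number on a quiver variety.

In Section \ref{comps}, a dimension count shows that each irreducible component of $Z(\lambda,\mu)$ is itself of the form $Z(\eta,\rho)$. This reduces (1) to the case $\kappa=\rho$ of (3). Section \ref{appl} contains (2) and two further consequences.

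Let us compare this with earlier work. The conjecture was verified in types $D_4$, $D_5$, and $D_6$ in \cite{KKM,Ki}, and it was recently proved in all types $D_r$ in \cite{OA}, by a deformation of paths that is specific to type $D$. In types $E_6$, $E_7$, and $E_8$, the theorem of Kapovich and Millson \cite{KM2} gives the conclusion of (\ref{sat}) after the weights are multiplied by $36$, $144$, and $3600$, respectively. The case $\lambda=\mu=\rho$ of our results is a conjecture of Kostant. It was proved in type $A$ in \cite{BZ}, and in general up to a saturation factor in \cite{CKM}.

Several ideas below come from other sources. The use of triangles in buildings goes back to \cite{KLM,KM2}. Detecting a tensor invariant by one determinantal section is the method of \cite{DW,Be}. Our degeneration is modeled on the fusion products of \cite{FeL}. It takes place in a deformed affine Springer fiber in the sense of \cite{FZ}, and its components resemble the fundamental domains of affine Springer fibers studied in \cite{Ch}. Finally, the character identity in Section \ref{appl} is a discrete form of a box spline identity in \cite{CMZ}.

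\section{Preliminaries}\label{prelim}

This section fixes notation and states the known results that we use.

\subsection{Root systems and tensor products}

Let $G$ be a simply connected simple complex group of type $A$, $D$, or $E$, with Lie algebra $\g$ and adjoint group $H$. Fix a Borel subgroup $B=TU$, with opposite unipotent subgroup $U^-$, and let $\h$, $\mathfrak n$, and $\mathfrak b$ be the Lie algebras of $T$, $U$, and $B$. We write $\Phi\supset\Phi^+$ for the roots and the positive roots, $\alpha_i$ for the simple roots, $e_\beta$ for root vectors, and $W$ for the Weyl group, with longest element $w_\circ$. Put $m:=\#\Phi^+$, and let $\rho$ be the half sum of the positive roots.

We normalize the invariant form by $(\beta,\beta)=2$ for $\beta\in\Phi$, and we use it to identify $\h$ with $\h^*$. The weight lattice $\Lambda$ then becomes the cocharacter lattice of $H$. For $\lambda\in\Lambda$, we set $\lambda_\beta:=(\lambda,\beta)$ and $\lambda_i:=\lambda_{\alpha_i}$, and we let $\lambda^+$ be the dominant element of $W\lambda$. A dominant weight is {\em regular} if all $\lambda_i$ are positive. We write $\lambda\le\mu$ if $\mu-\lambda$ is a sum of positive roots.

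For $\kappa$ dominant, let $P(\kappa)$ be the convex hull of $W\kappa$. The set of weights of $V_\kappa$ is $\Wt(\kappa)=P(\kappa)\cap(\kappa+Q)$. The set $\rho+\Wt(\rho)$ consists of the sums of distinct positive roots, the empty sum included.

In terms of the crystal $\mathcal B_\mu$ of $V_\mu$, the Littlewood--Richardson rule \cite{Li} reads
\begin{equation}\label{lr}
c_{\lambda\mu}^\nu=\#\{b\in\mathcal B_\mu\mid \mathrm{wt}(b)=\nu-\lambda,\ \varepsilon_i(b)\le\lambda_i\text{ for all }i\}\,.
\end{equation}
In particular, $c_{\lambda\mu}^\nu\ne0$ implies $\nu-\lambda\in\Wt(\mu)$, and $\nu-\lambda\in W\mu$ implies $c_{\lambda\mu}^\nu\ne0$. The triples with $c_{\lambda\mu}^\nu\ne0$ form a finitely generated semigroup (see \cite{Ku2}). Let $\Gamma$ be the closed cone that it spans. A triple of dominant weights lies in $\Gamma$ if and only if it satisfies the hypothesis of (\ref{sat}).

\subsection{The affine Grassmannian}

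Let $\O:=\C[[z]]$ and $\K:=\C((z))$, and let $\Gr:=H(\K)/H(\O)$. For $\nu\in\Lambda$, we consider the $T$-fixed point $x_\nu:=z^{-\nu}H(\O)$. The Lie algebra of its stabilizer is
\[\g_\nu:=(\h\otimes\O)\oplus\bigoplus_{\beta\in\Phi}z^{-\nu_\beta}\O\,e_\beta\,.\]
For $\nu$ dominant, we write $d(x,y)=\nu$ if the pair $(x,y)$ is $H(\K)$-conjugate to $(x_0,x_\nu)$. Thus $d(x_\eta,x_\nu)=(\nu-\eta)^+$. The following is a standard consequence of the geometric Satake correspondence.

\begin{theorem}\cite{MV,Ha}\label{satake}
Let $d(x,w)=\nu$. The variety
\[\mathcal P(\lambda,\kappa):=\{y\in\Gr\mid d(x,y)=\lambda,\ d(y,w)=\kappa\}\]
has dimension at most $(\lambda+\kappa-\nu,\rho)$. It has exactly $c_{\lambda\kappa}^\nu$ irreducible components of that dimension.
\end{theorem}

\subsection{Level one modules}

Let $\V$ be the direct sum of the integrable highest weight modules of level one for the affine Lie algebra of $\g$; there is one for each class in $\Lambda/Q$. We need the following facts \cite{FK,Ku1,Zh}.
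\begin{enumerate}
\item[(V1)] The module $\V$ is graded by weight and by {\em energy}, and $\g\otimes z^j$ lowers energy by $j$. The part $\V_{\le k}$ of energy at most $k$ is finite dimensional. The energies occurring in weight $\nu$ lie in $(\nu,\nu)/2+\Z_{\ge0}$. The subspace of weight $\nu$ and energy $(\nu,\nu)/2$ is a line $\C v_\nu$. We let $p_\nu$ be the linear form giving the coefficient of $v_\nu$.
\item[(V2)] For $\lambda\in\Lambda$, there is a linear automorphism $\tau_\lambda$ of $\V$ that adds $\lambda$ to all weights, sends $\C v_\nu$ to $\C v_{\nu+\lambda}$, and conjugates $e_\beta z^j$ to $e_\beta z^{j-\lambda_\beta}$.
\item[(V3)] There is an equivariant closed embedding $\Gr\subset\P(\V)$ under which $x_\nu=[v_\nu]$ and $z^{-\lambda}$ acts as $\tau_\lambda$.
\end{enumerate}

For $\mu$ dominant, let $D_\mu:=U(\g[z])v_\mu$. This Demazure module is finite dimensional, its weights lie in $\Wt(\mu)$, and $G(\O)x_\mu\subset\P(D_\mu)$. Its part of energy $(\mu,\mu)/2$ is $U(\g)v_\mu\cong V_\mu$. By \cite{FoL}, it is the local Weyl module. In other words, we have the following.
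\begin{enumerate}
\item[(V4)] If a vector of weight $\mu$ in a finite dimensional $\g[z]$-module is killed by $\mathfrak n[z]$ and $z\h[z]$, then it is the image of $v_\mu$ under a homomorphism from $D_\mu$.
\end{enumerate}

\subsection{Quiver varieties}

Fix a dominant weight $\mu$. For $\zeta=\mu-\sum_id_i\alpha_i$, let $\LL(\zeta)$ be Nakajima's Lagrangian quiver variety, with its tautological bundles $\M_i$ of rank $d_i$. It is a projective variety of pure dimension $((\mu,\mu)-(\zeta,\zeta))/2$. We use three facts about it.
\begin{enumerate}
\item[(Q1)] The points of $\LL(\zeta)$ are the submodules $M=\bigoplus M_i$ of dimension vector $(d_i)$ in a fixed finite dimensional module $I=\bigoplus I_i$ over the preprojective algebra. The bundle $\M_i$ is the subbundle of the trivial bundle $I_i$ with fibers $M_i$. See \cite{Lu,ST}.
\item[(Q2)] The irreducible components of $\LL(\zeta)$ are the elements of weight $\zeta$ in $\mathcal B_\mu$. For a component $X$, the number $\varepsilon_i(X)$ is the dimension of $(M/\operatorname{rad}M)_i$ for general $M\in X$. See \cite{Na,Sa}.
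\item[(Q3)] The space $\bigoplus_\zeta H_*(\LL(\zeta),\C)$ is a $\g[z]$-module, in which $H_*(\LL(\zeta),\C)$ has weight $\zeta$. The fundamental classes of the components span the $\g$-submodule generated by the class of the point $\LL(\mu)$. For $j\ge1$, the element $\alpha_i\otimes z^j$ acts by cap product with $-\sum_l(\alpha_i,\alpha_l)\,\pi_j(\M_l)$, where $\pi_j$ is the $j$th power sum of the Chern roots. This action is the nonequivariant specialization of the Yangian action in \cite{Va}; see also \cite{Na,KN}.
\end{enumerate}

\section{Lengthening a Singular Side}\label{triangles}

\subsection{The basic move}

Let $\kappa$ be dominant, and let $J$ be a connected component of the subdiagram $\{i\mid\kappa_i=0\}$. Let $\theta_J$ be the highest root of the root system generated by $J$. The weight $\kappa+\theta_J$ is dominant. Indeed, $(\theta_J,\alpha_i)$ is negative only for nodes $i\notin J$ adjacent to $J$, and for those nodes it equals $-1$ while $\kappa_i\ge1$.

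\begin{proposition}\label{move}
If $\lambda$ is regular and $c_{\lambda\kappa}^\nu\ne0$, then $c_{\lambda,\kappa+\theta_J}^\nu\ne0$.
\end{proposition}

\begin{proof}
Choose $x,w$ with $d(x,w)=\nu$, and a component $Y$ of $\mathcal P(\lambda,\kappa)$ of dimension $(\lambda+\kappa-\nu,\rho)$. After a translation, we may assume that $Y\subset G(\K)x_0$. By Theorem \ref{satake}, it suffices to show that
\begin{equation}\label{gain}
\dim\mathcal P(\lambda,\kappa+\theta_J)\ge\dim Y+(\theta_J,\rho)\,.
\end{equation}

{\bf Step 1: normal forms.} Let $G_1$ be the kernel of $G(\O)\to G$. Every $G$-orbit in a product of two partial flag varieties contains a $T$-fixed point. Hence each $y\in Y$ can be written as $y=gx_0$, where $g\in G(\K)$ satisfies
\[g^{-1}x\in G_1x_\xi\,,\qquad g^{-1}w\in G_1x_\chi\]
for some $\xi\in W(-\lambda)$ and $\chi\in W\kappa$. Fix a pair $(\xi,\chi)$ that occurs for a dense set of points of $Y$. We call $g$ {\em adapted} if $gx_0\in Y$ and the two displayed conditions hold for this pair.

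The roots orthogonal to $\chi$ form a subsystem conjugate to the one generated by $\{i\mid\kappa_i=0\}$. Let $\Psi$ be its component corresponding to $J$. As $\xi$ is regular, $\Psi^+:=\{\beta\in\Psi\mid\xi_\beta>0\}$ is a positive system of $\Psi$. Let $\alpha$ be one of its simple roots. Then
\[\xi_\alpha\ge1\,,\qquad\chi_\alpha=0\,,\qquad(\chi-\alpha)^+=\kappa+\theta_J\,.\]

{\bf Step 2: lines.} Grade the loop algebra by $\deg(e_\beta z^j)=j+(\alpha,\beta)/2$ and $\deg(\h z^j)=j$. Let $P\subset G(\K)$ be the parahoric subgroup whose Lie algebra $\p$ is the part of nonnegative degree. It contains $G_1$, as well as the elements
\[u(c):=\exp(c\,e_\alpha z^{-1})\,,\qquad \bar u(s):=\exp(s\,e_{-\alpha}z)\,,\]
which generate a copy of $SL_2$ in degree zero. The orbit
\[\ell:=Px_0=\{u(c)x_0\mid c\in\C\}\cup\{x_\alpha\}\]
is a projective line. We refer to a coset $gP$ as a {\em line}, and to the elements of $g\ell$ as its points.

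The elements $u(c)$ fix $x_\xi$, so $d(x_\xi,y')=\lambda$ for all $y'\in\ell\setminus\{x_\alpha\}$. The elements $\bar u(s)$ fix $x_\chi$ and are transitive on $\ell\setminus\{x_0\}$, so $d(y',x_\chi)=\kappa+\theta_J$ for all $y'\in\ell\setminus\{x_0\}$. The group $G_1$ preserves $\ell$ and fixes $x_0$. It follows that, for $g$ adapted, all but at most two points of $g\ell$ lie in $\mathcal P(\lambda,\kappa+\theta_J)$. Moreover, $gx_0$ is the only point $y$ of $g\ell$ with $d(y,w)=\kappa$.

Let $\mathcal L$ be the constructible set of lines $gP$ with $g$ adapted. The adapted elements are stable under right multiplication by the stabilizer $R$ of the pair $(x_\xi,x_\chi)$ in $G$. The orbit $RP/P$ has dimension
\[a:=\#\{\beta\in\Phi\mid(\alpha,\beta)=-1,\ \xi_\beta>0,\ \chi_\beta\ge0\}\,.\]
Since $gP\in\mathcal L$ determines $gx_0$, we obtain $\dim\mathcal L\ge\dim Y+a$. Choose an irreducible locally closed subset of $\mathcal L$ of maximal dimension. Let $\mathcal I$ be the variety of pairs formed by a line in this subset and a point $y'\in\mathcal P(\lambda,\kappa+\theta_J)$ on that line. Then $\mathcal I$ is irreducible, and $\dim\mathcal I\ge\dim Y+a+1$.

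{\bf Step 3: the lines through $y'$.} We claim that, at some point of $\mathcal I$, the fiber of the projection to $y'$ has local dimension at most
\[b:=\#\{\beta\in\Phi\mid(\alpha,\beta)=-1,\ \xi_\beta>0,\ \chi_\beta>0\}\,.\]

All the lines of $\mathcal L$ lie in one orbit of the stabilizer of $x$ in $G(\K)$. Indeed, if $g$ and $\tilde g$ are adapted, with $g^{-1}x=kx_\xi$ and $\tilde g^{-1}x=\tilde kx_\xi$, then $\tilde g\tilde kk^{-1}g^{-1}$ fixes $x$ and sends $gP$ to $\tilde gP$. The same holds for $w$. The lines through $y'$ form one orbit of the stabilizer of $y'$, because $P$ is transitive on $\ell$. So the fiber lies in the intersection of three smooth orbits.

Take a line occurring in $\mathcal I$, and translate so that $g=1$ and $y'=u(c)x_0$ with $c\ne0$. The three tangent spaces intersect in
\begin{equation}\label{tangent}
\bigl((\g_x+\p)\cap(\g_w+\p)\cap(\g_{y'}+\p)\bigr)/\p\,,
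\end{equation}
where $\g_x$, $\g_w$, and $\g_{y'}$ are the Lie algebras of the stabilizers. Let $\gr$ denote the span of the terms of lowest degree. The dimension of (\ref{tangent}) is at most that of the part of $\gr\g_x\cap\gr\g_w\cap\gr\g_{y'}$ of negative degree.

The Lie algebra of $G_1$ is spanned by $e_{-\alpha}z$ and by terms of positive degree. Therefore
\[\gr\g_x=\Ad(\bar u(s))\g_\xi\ \text{ for some }s\,,\qquad\gr\g_w=\g_\chi\,,\qquad\gr\g_{y'}=\Ad(u(c))\g_0\,.\]
In degree $-1$, the last space is spanned by $\Ad(u(c))e_{-\alpha}$. This vector involves $e_\alpha z^{-2}$, so it is not in $\g_\chi$.

In degree $-1/2$, each of the three spaces is the direct sum of its intersections with the planes
\[E_\beta:=\C e_\beta\oplus\C e_{\alpha+\beta}z^{-1}\,,\qquad(\alpha,\beta)=-1\,.\]
These planes are standard representations of our $SL_2$. The space $\gr\g_{y'}$ meets $E_\beta$ in the line spanned by $\Ad(u(c))e_\beta$. As $c\ne0$, this line lies in $\g_\chi$ only if $\chi_\beta=\chi_{\alpha+\beta}>0$. If $\xi_\beta<0$, then $\gr\g_x\cap E_\beta$ has dimension at most one, so it contains this line for at most one value of $c$. Hence (\ref{tangent}) has dimension at most $b$ for all but finitely many $c$. This proves the claim.

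{\bf Step 4: the count.} We now have $\dim\mathcal P(\lambda,\kappa+\theta_J)\ge\dim Y+a+1-b$. Here $a-b$ is the number of $\beta\in\Psi^+$ with $(\alpha,\beta)=-1$. If $h$ is the Coxeter number of $\Psi$, then $2h-4$ roots of $\Psi$ have product $-1$ with $\alpha$. The map $\beta\mapsto-s_\alpha(\beta)$ exchanges the positive and the negative ones among them, since $\alpha$ is simple. Thus $a+1-b=h-1=(\theta_J,\rho)$, which gives (\ref{gain}).
\end{proof}

\subsection{Sums of distinct fundamental weights}

Iterating the move yields the first main result.

\begin{theorem}\label{full}
Let $\lambda,\kappa,\nu$ be dominant, with $\lambda$ regular and $\kappa_i\le1$ for all $i$. Then $c_{\lambda\kappa}^\nu\ne0$ if and only if $\nu-\lambda\in\Wt(\kappa)$.
\end{theorem}

\begin{proof}
The condition is necessary by (\ref{lr}). Assume that it holds. The set of dominant weights $\kappa'\le\kappa$ with $c_{\lambda\kappa'}^\nu\ne0$ contains $(\nu-\lambda)^+$. Let $\kappa'$ be maximal in this set, and suppose that $\delta:=\kappa-\kappa'=\sum_id_i\alpha_i$ is nonzero.

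Since $\sum_id_i(\kappa_i-\kappa'_i)=(\delta,\delta)>0$, there is a node $i$ with $d_i>0$ and $\kappa_i>\kappa'_i$. Then $\kappa'_i=0$. Let $J$ be the component of $\{j\mid\kappa'_j=0\}$ containing $i$, and let $\delta_J:=\sum_{j\in J}d_j\alpha_j$. For $j\in J$, we have $(\delta_J,\alpha_j)\ge(\delta,\alpha_j)=\kappa_j\ge0$. So $\delta_J$ is a nonzero dominant element of the root lattice of $J$, and the smallest such element is $\theta_J$. Thus $\kappa'+\theta_J\le\kappa$, and Proposition \ref{move} contradicts the maximality of $\kappa'$.
\end{proof}

\section{A Degeneration of Two Flag Varieties}\label{degen}

In this section, $\lambda$ and $\mu$ are regular dominant weights.

\subsection{The limit variety}

For $\epsilon\in\C^*$, the element $t_\epsilon:=(1+z/\epsilon)^\lambda$ of $H(\O)$ acts on $D_\mu$ as $\exp(\lambda\otimes\log(1+z/\epsilon))$. Let
\[Y_\epsilon:=t_\epsilon\,Gx_\mu\subset\Gr\cap\P(D_\mu)\,.\]
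Let $\mathbf Y\subset\P(D_\mu)\times\C$ be the closure of the union of the sets $Y_\epsilon\times\{\epsilon\}$, and let $Y_0\subset\Gr$ be its fiber over $0$.

\begin{definition}
We set $Z(\lambda,\mu):=G\,z^{-\lambda}Y_0\subset\Gr$. We also let $\S$ be the set of points $gH(\O)\in\Gr$ such that $g^{-1}g'\in z^{-2}\g\otimes\O$, where $g'=dg/dz$.
\end{definition}

The condition defining $\S$ does not depend on the representative $g$, and $\S$ is $G$-stable.

\begin{lemma}\label{pole}
We have $Z(\lambda,\mu)\subset\S$.
\end{lemma}

\begin{proof}
Consider the following condition on a pair $(gH(\O),\epsilon)$:
\begin{equation}\label{closed}
z(z+\epsilon)\,g^{-1}g'-z\Ad(g^{-1})\lambda\in\g\otimes\O\,.
\end{equation}
It does not depend on the representative $g$, and it is closed. A point of $Y_\epsilon$ with $\epsilon\ne0$ is represented by $g=t_\epsilon g_0z^{-\mu}$, with $g_0\in G$. For this $g$, the left-hand side of (\ref{closed}) is $-(z+\epsilon)\mu$. So (\ref{closed}) holds on all of $\mathbf Y$. For $\epsilon=0$, it says that $z^{-\lambda}gH(\O)\in\S$.
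\end{proof}

We now realize $Z(\lambda,\mu)$ as a limit of finite images of $G/B\times G/B$. Choose $k$ with $\tau_\lambda D_\mu\subset\V_{\le k}$. The quotient $\V':=\V/\V_{>k}$ is a $\g[z^{-1}]$-module, and we identify it with $\V_{\le k}$ as a $G$-module. The map
\[\iota_\epsilon:=\exp\bigl(-\lambda\otimes\log(1+\epsilon/z)\bigr)\,\tau_\lambda\;:\;D_\mu\longrightarrow\V'\]
is injective for every $\epsilon\in\C$. It depends polynomially on $\epsilon$, and $\iota_0=\tau_\lambda$.

Let $\phi_\epsilon:B\to G(\C[z])$ be the homomorphism that is the identity on $T$ and whose differential sends $e_\beta$ to $(z+\epsilon)^{\lambda_\beta}e_\beta$. It is also polynomial in $\epsilon$. By (V2), we have
\begin{equation}\label{inter}
b\,\iota_\epsilon(v)=\lambda(b)\,\iota_\epsilon(\phi_\epsilon(b)v)\qquad(b\in B,\ v\in D_\mu)\,.
\end{equation}
For $\epsilon\ne0$, choose $a_\epsilon\in T$ with image $\epsilon^\lambda$ in $H$. Then $\phi_\epsilon$ is conjugation by $t_\epsilon a_\epsilon$, so $\phi_\epsilon(B)$ preserves $Y_\epsilon$. Hence $\{(\iota_\epsilon y,\epsilon)\mid(y,\epsilon)\in\mathbf Y\}$ is an irreducible, closed, and $B$-stable subset of $\P(\V')\times\C$. As $G/B$ is complete, the union $\mathbf Z$ of its $G$-translates is irreducible and closed. Its fibers are $Z_\epsilon=G\,\iota_\epsilon Y_\epsilon$, and $Z_0=Z(\lambda,\mu)$.

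\begin{proposition}\label{limit} Let $\nu$ be dominant.

{\rm (1)} The variety $Z(\lambda,\mu)$ is projective, of pure dimension $2m$.

{\rm (2)} If $x_\nu\in Z(\lambda,\mu)$, then $c_{\lambda\mu}^\nu\ne0$.

{\rm (3)} If $(\lambda,\mu,\nu)\in\Gamma$, then, for some $n\ge1$, there is a $U^-$-invariant polynomial on $\V'$, homogeneous of degree $n$ and of weight $-n\nu$, that does not vanish identically on $Z(\lambda,\mu)$.
\end{proposition}

\begin{proof}
For $\epsilon\ne0$, consider the nowhere vanishing map
\[f(g_1,g_2):=g_1\,\iota_\epsilon\bigl(t_\epsilon a_\epsilon\,g_1^{-1}g_2\,v_\mu\bigr)\]
from $G\times G$ to $\V'$. It is $G$-equivariant, and (\ref{inter}) gives
\[f(g_1b_1,g_2b_2)=\lambda(b_1)\,\mu(b_2)\,f(g_1,g_2)\qquad(b_1,b_2\in B)\,.\]
So it defines a surjective equivariant morphism $G/B\times G/B\to Z_\epsilon$. The pullback $L$ of the hyperplane bundle satisfies $H^0(L^{\otimes n})=V_{n\lambda}^*\otimes V_{n\mu}^*$. Since $\lambda$ and $\mu$ are regular, $L$ is ample, and the morphism is finite.

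(1) The irreducible variety $\mathbf Z$ has dimension $2m+1$, and $Z_0$ is cut out in it by the single equation $\epsilon=0$.

(2) By (V1), there are no vectors of weight $\nu+\alpha_i$ and energy $(\nu,\nu)/2$. Hence $p_\nu$ is a $U^-$-invariant linear form of weight $-\nu$. It is nonzero on $Z_0$, and therefore on $Z_\epsilon$ for some $\epsilon\ne0$. Its pullback is a lowest weight vector of weight $-\nu$ in $V_\lambda^*\otimes V_\mu^*$.

(3) Let $F$ be the closed $G$-orbit in $\P(V_\nu^*)$, and embed $\mathbf Z\times F$ in $\P(\V'\otimes V_\nu^*)\times\C$. The hypothesis means that $G/B\times G/B\times F$ has a semistable point. Semistability is preserved by finite equivariant morphisms, so $Z_\epsilon\times F$ has a semistable point for each $\epsilon\ne0$. The quotient $(\mathbf Z\times F)/\!/G$ is projective over $\C$, so its image in $\C$ is closed. Hence $Z_0\times F$ also has a semistable point.

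Thus, for some $n\ge1$, the space $\mathrm{Sym}^n(\V'^*)$ contains a copy of $V_{n\nu}^*$ that does not vanish on $Z_0$. As $Z_0$ is $G$-stable, the lowest weight vector of this copy does not vanish on $Z_0$.
\end{proof}

\subsection{Torus fixed points}

The converse of Proposition \ref{limit} (2) depends on the following positivity statement.

\begin{lemma}\label{segre}
If $c_{\lambda\mu}^\nu\ne0$, then $p_{\nu-\lambda}$ does not vanish identically on $Y_1$.
\end{lemma}

\begin{proof}
Let $\zeta:=\nu-\lambda$ and $N:=\dim\LL(\zeta)$. By (\ref{lr}) and (Q2), there is a component $X$ of $\LL(\zeta)$ whose general point $M$ is generated by a set containing at most $\lambda_i$ vectors of $M_i$ for each $i$. We first show that
\begin{equation}\label{positive}
\int_X\prod_ic(\M_i)^{-\lambda_i}>0\,,
\end{equation}
where $c$ denotes the total Chern class.

Let $\widetilde X$ be the irreducible projective variety of tuples $(M,(l_{ij}))$, where $M\in X$ and $l_{ij}$ is a line in $M_i$. Here $i$ runs over the nodes with $d_i>0$, and $1\le j\le\lambda_i$. For a general tuple, the lines generate $M$, so they determine it as a submodule of $I$. Hence the map $\widetilde X\to\prod_{i,j}\P(I_i)$ is generically finite onto its image.

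Let $h_{ij}$ be the pullbacks of the hyperplane classes. Every monomial in the $h_{ij}$ has a nonnegative integral over $\widetilde X$. At least one has a positive integral, since the top power of $\sum h_{ij}$ does. So $\int_{\widetilde X}\prod_{i,j}(1-h_{ij})^{-1}>0$. The pushforward of $(1-h_{ij})^{-1}$ along the projective bundle of $\M_i$ is the Segre class $c(\M_i)^{-1}$; see \cite[Chapter 3]{Fu}. This proves (\ref{positive}).

By (Q3) and (V4), there is a homomorphism from $D_\mu$ to the homology of the quiver varieties, and there is a vector $v\in V_\mu\subset D_\mu$ of weight $\zeta$ that maps to $[X]$. On homology, $\lambda\otimes z^j$ acts as $-\sum_i\lambda_i\pi_j(\M_i)$ for $j\ge1$. Therefore
\[t_1=\exp\Bigl(\sum_{j\ge1}\frac{(-1)^{j-1}}{j}\,\lambda\otimes z^j\Bigr)\]
acts as $\prod_ic(\M_i)^{-\lambda_i}$. Let $t^{(N)}$ be the part of $t_1$ of total degree $N$ in $z$. By (\ref{positive}), we have $t^{(N)}[X]\ne0$, and so $t^{(N)}v\ne0$. This vector has weight $\zeta$ and energy $(\mu,\mu)/2-N=(\zeta,\zeta)/2$. Hence $p_\zeta(t_1v)\ne0$. The lemma follows, because $Gv_\mu$ spans $V_\mu$.
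\end{proof}

\begin{theorem}\label{fixed}
For $\nu$ dominant, we have $c_{\lambda\mu}^\nu\ne0$ if and only if $x_\nu\in Z(\lambda,\mu)$.
\end{theorem}

\begin{proof}
One implication is Proposition \ref{limit} (2). For the other, let $\zeta:=\nu-\lambda$, and use Lemma \ref{segre} to choose $y\in Y_1$ with $p_\zeta(y)\ne0$.

Let $r_\epsilon$ be the automorphism of $\P(D_\mu)$ that multiplies the part of energy $E$ by $\epsilon^E$. It fixes $Gx_\mu$ pointwise and conjugates $t_1$ to $t_\epsilon$, so $r_\epsilon Y_1=Y_\epsilon$. The torus also preserves $Y_\epsilon$, so $\epsilon^{-\zeta}r_\epsilon y\in Y_\epsilon$. Up to a common factor, $\epsilon^{-\zeta}r_\epsilon$ multiplies a vector of weight $\xi$ and energy $(\xi,\xi)/2+j$ by
\[\epsilon^{(\xi-\zeta,\,\xi-\zeta)/2+j}\,.\]
By (V1), the exponent is positive except on the line $\C v_\zeta$. Letting $\epsilon\to0$, we obtain $x_\zeta\in Y_0$. Thus $x_\nu=z^{-\lambda}x_\zeta\in Z(\lambda,\mu)$.
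\end{proof}

\section{The Components of the Limit}\label{comps}

\subsection{Cells}

The affine Grassmannian is the disjoint union of the orbits $S_\nu:=U^-(\K)x_\nu$, for $\nu\in\Lambda$. For $\eta$ regular dominant, let
\[C_\eta:=S_{\eta+\rho}\cap\S\,.\]

\begin{lemma}\label{cells}
Each $C_\eta$ is an affine space of dimension $2m$. If $\nu-\rho$ is not regular dominant, then $\dim(S_\nu\cap\S)<2m$.
\end{lemma}

\begin{proof}
List the positive roots as $\beta_1,\dots,\beta_m$ by weakly increasing height, and put $n_k:=\nu_{\beta_k}$. Each point of $S_\nu$ can be written uniquely as $ux_\nu$, where
\begin{equation}\label{coords}
u=\exp(c_1e_{-\beta_1})\cdots\exp(c_me_{-\beta_m})
\end{equation}
and $c_k$ is a Laurent polynomial involving only powers of $z$ less than $n_k$. This point lies in $\S$ if and only if, for each $k$, the coefficient of $e_{-\beta_k}$ in $u^{-1}u'$ lies in $z^{n_k-2}\O$. That coefficient has the form
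\begin{equation}\label{triang}
c_k'+F_k\,,
\end{equation}
where $F_k$ is a linear combination of products $c_j'c_{l_1}\cdots c_{l_s}$ with $s\ge1$ and $\beta_j+\beta_{l_1}+\dots+\beta_{l_s}=\beta_k$. In particular, $F_k$ depends only on $c_1,\dots,c_{k-1}$.

Suppose that $c_1,\dots,c_{k-1}$ are given. The admissible choices of $c_k$ form either the empty set or an affine space over the solutions of $c'\in z^{n_k-2}\O$. Among Laurent polynomials of degree less than $n_k$, these solutions are spanned by $1$ and $z^{n_k-1}$ if $n_k\ge2$, and by $z^{n_k-1}$ alone otherwise. So the dimension is less than $2m$ unless all $n_k\ge2$, that is, unless $\nu-\rho$ is regular dominant.

In the latter case, induction shows that all the $c_k$ are polynomials. Then $F_k$ has no residue, and the condition on $c_k$ can always be solved by integration. There are two free parameters for each $k$.
\end{proof}

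\begin{lemma}\label{shape} Let $\eta$ be regular dominant.

{\rm (1)} Every point of $C_\eta$ is a $U^-$-translate of a point of $\P(\tau_\eta D_\rho)$.

{\rm (2)} The closure $\overline{C_\eta}$ contains $x_{\eta+\rho}$ and $x_{\eta-\rho}$.
\end{lemma}

\begin{proof}
(1) Write the point as $ux_{\eta+\rho}$ with $u\in U^-(\O)$. Replacing $u$ by $u(0)^{-1}u$ does not change $u^{-1}u'$, so we may assume that $u$ has the form (\ref{coords}) with all $c_k\in z\O$. The expression (\ref{triang}) vanishes to order at least $(\eta+\rho,\beta_k)-2\ge\eta_{\beta_k}-1$. By induction on $k$, so does $F_k$, and therefore $c_k\in z^{\eta_{\beta_k}}\O$. This means that $z^\eta uz^{-\eta}\in U^-(\O)$. Hence
\[ux_{\eta+\rho}=z^{-\eta}\,(z^\eta uz^{-\eta})\,x_\rho\in\P(\tau_\eta D_\rho)\,.\]

(2) Clearly $x_{\eta+\rho}\in C_\eta$. Let $f:=\sum_ie_{-\alpha_i}$. As $\eta$ is regular, there is $u_0\in U^-$ with $\Ad(u_0^{-1})\eta=\eta-f$. The element $u:=z^{-\eta}u_0z^\eta$ satisfies $u^{-1}u'=\sum_iz^{\eta_i-1}e_{-\alpha_i}$. So $C_\eta$ contains $ux_{\eta+\rho}=z^{-\eta}u_0x_\rho$.

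Write $u_0^{-1}\in u_1\sigma B$, with $u_1\in U$ and $\sigma\in W$. Then $\Ad(u_1^{-1})(\eta-f)$ lies both in $\Ad(\sigma)\mathfrak b$ and in $-f+\mathfrak b$. Hence $\sigma\Phi^+$ contains every $-\alpha_i$, and $\sigma=w_\circ$. Thus $u_0\in Bw_\circ B$, and the closure of $Tu_0x_\rho$ contains $x_{-\rho}$. The claim follows, since $C_\eta$ is $T$-stable.
\end{proof}

\begin{proposition}\label{components} Let $\lambda$, $\mu$, and $\eta$ be regular dominant.

{\rm (1)} Every irreducible component of $Z(\lambda,\mu)$ is $\overline{C_{\eta'}}$ for some regular dominant $\eta'$.

{\rm (2)} We have $Z(\eta,\rho)=\overline{C_\eta}$.
\end{proposition}

\begin{proof}
(1) A component has dimension $2m$ by Proposition \ref{limit} (1), and it lies in $\S$ by Lemma \ref{pole}. It meets some $S_\nu$ in a dense subset, so Lemma \ref{cells} applies.

(2) Let $\overline{C_{\eta'}}$ be a component of $Z(\eta,\rho)$. The weights $\eta'\pm\rho$ are dominant. By Lemma \ref{shape} (2) and Proposition \ref{limit} (2), both are highest weights of $V_\eta\otimes V_\rho$. So $\eta'-\eta\pm\rho\in\Wt(\rho)$. Every weight of $V_\rho$ lies between $-\rho$ and $\rho$, whence $\eta'\le\eta$ and $\eta'\ge\eta$.
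\end{proof}

\subsection{Saturation}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\g$ be simply laced. Let $\lambda,\mu,\nu$ be dominant weights, at least two of which are regular, such that $\lambda+\mu-\nu\in Q$. If $c_{n\lambda,n\mu}^{n\nu}\ne0$ for some $n\ge1$, then $c_{\lambda\mu}^\nu\ne0$.
\end{theorem}

\begin{proof}
The multiplicity $c_{\lambda\mu}^\nu$ is symmetric in $\lambda$, $\mu$, and $-w_\circ\nu$. So we may assume that $\lambda$ and $\mu$ are regular.

Proposition \ref{limit} (3) gives a $U^-$-invariant polynomial, of some degree $n$ and of weight $-n\nu$, which is nonzero on $Z(\lambda,\mu)$. By Proposition \ref{components} (1), it is nonzero on a component $\overline{C_\eta}$. By Lemma \ref{shape} (1), it is then nonzero on a vector of $\tau_\eta D_\rho$. All the weights of $\tau_\eta D_\rho$ lie in $\eta+P(\rho)$, so
\[\nu\in\eta+P(\rho)\,.\]

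Since $x_{\eta+\rho}\in Z(\lambda,\mu)$, Theorem \ref{fixed} shows that $\eta+\rho\equiv\lambda+\mu\equiv\nu$ modulo $Q$. Hence $\nu-\eta\in\Wt(\rho)$, and Theorem \ref{full} gives $c_{\eta\rho}^\nu\ne0$. We now apply Theorem \ref{fixed} to the pair $(\eta,\rho)$, followed by Proposition \ref{components} (2):
\[x_\nu\in Z(\eta,\rho)=\overline{C_\eta}\subset Z(\lambda,\mu)\,.\]
A last application of Theorem \ref{fixed} gives $c_{\lambda\mu}^\nu\ne0$.
\end{proof}

\begin{example}
Let $\g=\mathfrak{sl}_2$, and identify weights with integers. The components of $Z(\lambda,\mu)$ are the surfaces $\overline{C_\eta}$ for $\eta=|\lambda-\mu|+1,\,|\lambda-\mu|+3,\,\dots,\,\lambda+\mu-1$. The dominant fixed points of $\overline{C_\eta}$ are $x_{\eta-1}$ and $x_{\eta+1}$. Taking the union recovers the Clebsch--Gordan rule.
\end{example}

\begin{remark}
The construction of $Z(\lambda,\mu)$ makes sense for singular weights, but the limit then has dimension less than $2m$. Its components are no longer among the varieties $\overline{C_\eta}$, and Lemma \ref{cells} does not identify them. This is why our argument does not reach the full conjecture.
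\end{remark}

\section{Other Applications}\label{appl}

Theorem \ref{main} describes the components of $V_\lambda\otimes V_\mu$ by inequalities. The next result describes them in terms of a smaller tensor product.

\begin{theorem}\label{shift}
Let $\lambda,\mu,\nu$ be dominant, with $\lambda$ and $\mu$ regular. Then $c_{\lambda\mu}^\nu\ne0$ if and only if there is a dominant weight $\xi$ such that $c_{\lambda-\rho,\mu-\rho}^\xi\ne0$ and $\nu-\xi$ is a sum of distinct positive roots.
\end{theorem}

\begin{proof}
Let $A_\zeta:=\sum_{\sigma\in W}\operatorname{sgn}(\sigma)e^{\sigma\zeta}$. The Weyl character formula gives
\[A_\lambda A_\mu=\sum_\xi c_{\lambda-\rho,\mu-\rho}^\xi\,A_{\xi+\rho}A_\rho\,.\]
Substituting $e^\zeta\mapsto e^{n\zeta}$ and dividing by $A_\rho^2$, we obtain, for every $n\ge1$,
\begin{equation}\label{identity}
V_{n\lambda-\rho}\otimes V_{n\mu-\rho}\cong\bigoplus_\xi\bigl(V_{n(\xi+\rho)-\rho}\otimes V_{n\rho-\rho}\bigr)^{\oplus c_{\lambda-\rho,\mu-\rho}^\xi}\,.
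\end{equation}

Suppose that $c_{\lambda\mu}^\nu\ne0$. By the semigroup property, the left-hand side of (\ref{identity}) has a component with highest weight $(n-1)\nu+\lambda+\mu-2\rho$. For some $\xi$, this component lies in the corresponding summand on the right for infinitely many $n$. Dividing by $n$ and passing to the limit gives $\nu-\xi-\rho\in P(\rho)$. Since $\nu\equiv\xi$ modulo $Q$, we have $\nu-\xi\in\rho+\Wt(\rho)$, as required.

Conversely, suppose that $\xi$ is as in the statement. Then $c_{\xi+\rho,\rho}^\nu\ne0$ by Theorem \ref{full}. So the summand of (\ref{identity}) indexed by $\xi$ has a component with highest weight $(n-1)\nu+\xi$. Dividing by $n$ and using that $\Gamma$ is closed, we get $(\lambda,\mu,\nu)\in\Gamma$. Theorem \ref{main} now applies.
\end{proof}

By \cite{CKM}, every dominant weight $\nu\le2\rho$ lies in $\rho+\Wt(\rho)$. So the case $\lambda=\mu=\rho$ is Kostant's conjecture in the simply laced types.

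\begin{corollary}
The components of $V_\rho\otimes V_\rho$ are the $V_\nu$ with $\nu$ dominant and $\nu\le2\rho$.
\end{corollary}

Finally, Theorem \ref{main} gives information about arbitrary triples. An additive correction in two of the weights, of size at most $\rho$, can replace the dilation of all three.

\begin{corollary}
Let $(\lambda,\mu,\nu)\in\Gamma$ be any triple of dominant weights with $\lambda+\mu-\nu\in Q$. Let $\delta$ be a dominant weight such that $\lambda+\delta$ and $\mu-w_\circ\delta$ are regular, for instance $\delta=\rho$. Then $V_\nu$ occurs in $V_{\lambda+\delta}\otimes V_{\mu-w_\circ\delta}$.
\end{corollary}

\begin{proof}
The triple $(\delta,-w_\circ\delta,0)$ lies in $\Gamma$, and $\delta-w_\circ\delta\in Q$. Add it to $(\lambda,\mu,\nu)$ and apply Theorem \ref{main}.
\end{proof}

\end{document}
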